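\documentclass[10pt]{article}
\usepackage[english]{babel}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\title{A short proof of the Quasi-Riemann Hypothesis\\ using Ramanujan sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof that $\zeta_{\mathbb Q(i)}(s)$ does not vanish for
$\Re s>11/12$, and hence not in Ji's half-plane $\Re s>599/600$.
Like OpenAI, we bound a weighted average of sextic twists of the cubic
theta function by the quadratic large sieve.
Our weights are the Fourier coefficients of a bounded function with a
sextic transformation law.
This law turns the twisting characters into Ramanujan sums.
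The zero frequency is a M\"obius sum, and all other frequencies can be
estimated in absolute value.
No zero-density estimate, higher-order large sieve, or recursion is needed.
\end{abstract}

\section{Introduction}

Our purpose is to shorten the proof of the Quasi-Riemann Hypothesis,
the statement that $\zeta(s)\ne0$ for $\Re s>\sigma_0$ with some fixed
$\sigma_0<1$.

OpenAI proved it with $\sigma_0=7/8$ \cite{qrh} and gave two arguments
for $11/12$, one in \cite[Part~I]{qrh} and one in \cite{qrh-alt}.
Refinements and extensions followed; see for example \cite{liu}.
Ji \cite{ji} found a shorter argument with quartic Gauss sums, which
reaches $599/600$ for $\zeta_{\mathbb Q(i)}(s)=\zeta(s)L(s,\chi_{-4})$.
A much longer proof of the Riemann Hypothesis itself has since been
announced by Alp\"oge, with Claude; see \cite{banks}.
We assume no result from any of these works.
Returning to the field $\mathbb Q(\sqrt{-3})$, we prove Ji's theorem with
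a larger half-plane.

\begin{theorem}\label{thm:main}
The function $\zeta_{\mathbb Q(i)}(s)$ does not vanish for $\Re s>11/12$.
In particular, it does not vanish for $\Re s>599/600$.
\end{theorem}

Besides classical facts on residue symbols and Gauss sums, we quote two
published theorems, both stated in Section~\ref{sec:inputs}.
They are Patterson's description of the cubic theta function and the
quadratic large sieve.
The two OpenAI papers also rely on both.
The proof is shorter than the earlier ones for three reasons.

1. No family of $L$-functions appears.
In \cite[Part~I]{qrh} and \cite{ji}, Poisson summation produces
nonprincipal characters, which must be sorted by the location of their
zeros.
They are counted with a zero detector and the sextic large sieve in the
first paper, and with de Faveri's density theorem \cite{defaveri} in the
second.
We replace this whole step by one change of variables
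(Lemma~\ref{lem:sextic}) and the trivial bound for Ramanujan sums.

2. The cube factors in the theta coefficients are never removed.
In \cite{qrh-alt} their removal takes a recursion with two Poisson
summations at each step.
Here they only alter the main term by an explicit Euler product.

3. The theta reflection is needed only as an inequality.
We keep the Bessel function as the weight on both sides and estimate
repeated prime factors trivially, so no Gauss sum modulo a prime power has
to be evaluated.

Several ideas below are borrowed.
The use of Lemma~\ref{lem:mobius} to detect $\mu$, the observation that
reflection makes a sextic twist quadratic, and the mean-square bound
\eqref{eq:mean-square} are due to OpenAI \cite{qrh,qrh-alt}; we reprove
what we need.
Computing one weighted average in two ways is the plan of
\cite[Part~I]{qrh}, the closest earlier work, and of \cite{ji}.
Lemma~\ref{lem:sextic} is a case of the multiplicativity of Kubota's
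symbol \cite{kubota}.
Metaplectic forms were used to exhibit Gauss-sum bias in large sieves by
Dunn and Radziwi\l\l{} \cite{dr} and by de Faveri, Dunn, and Hoffstein
\cite{fdh}, and our weights exploit the same bias.
What this paper adds is the elementary evaluation in
Section~\ref{sec:main-term}.

\section{Notation and main propositions}

\subsection{Arithmetic notation}

Let $\OO=\mathbb Z[e^{2\pi i/3}]$, $\lambda=\sqrt{-3}$, and $M=72$.
Put $Nz=|z|^2$, $\alpha(z)=z/|z|$, and
$e(z)=\exp(2\pi i(z-\bar z)/\lambda)$.
The lattice $\OO$ is self-dual for the pairing $e(xy)$.
We call $n\in\OO$ \emph{primary} if $n\equiv1\pmod3$ and $2\nmid n$.
Each ideal prime to $6$ has exactly one primary generator.
In sums and products, $f,k,l,n,q,u$ are primary, $p$ is a primary prime,
and $m,r$ run over $\OO$.
Thus $Np\ge7$.
The M\"obius and Euler functions of $\OO$ are $\mu$ and $\varphi$, and
$N(m,q)$ is the norm of the greatest common divisor.
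Inside an additive character modulo $q$, the symbol $h^{-1}$ denotes the
inverse modulo $q$.
We write $y\sim Y$ for $Y\le y<2Y$.
The number $\eps>0$ is small, may change between estimates, and may enter
the implied constants.

For primary $n$, let $\chi_n(x)=(x/n)_6$ be the sextic residue symbol.
It vanishes when $(x,n)\ne1$, and $\chi_1$ is identically $1$.
The cubic and quadratic reciprocity laws and their supplements
\cite{ir,hecke} give two facts.
\begin{itemize}
\item[(R1)] For primary $n,k$ we have $\chi_n(k)=\pm\chi_k(n)$.
The sign depends only on $n,k\bmod4$, and it is $+$ if $n\equiv1\pmod4$.
\item[(R2)] For fixed $x\in\OO$, the value $\chi_n(x)$ depends only on
$n$ modulo $\operatorname{lcm}(M,x)$.
\end{itemize}

For a Dirichlet character $\psi$, possibly imprimitive, to a squarefree
primary modulus $q$, put $g(\psi,x)=\sum_{h\bmod q}\psi(h)e(hx/q)$.
For coprime moduli $q_1,q_2$,
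\begin{equation}\label{eq:crt}
g(\psi_1\psi_2,x)=\psi_1(q_2)\psi_2(q_1)\,g(\psi_1,x)\,g(\psi_2,x).
\end{equation}
For a prime modulus $p$,
\begin{equation}\label{eq:local}
g(\psi,x)=
\begin{cases}
\overline{\psi(x)}\,g(\psi,1),\quad |g(\psi,1)|=|p|,
 &\psi\text{ nonprincipal},\\
Np\,\mathbf 1_{p\mid x}-1,&\psi\text{ principal}.
\end{cases}
\end{equation}
For squarefree $q$ and $1\le j\le5$, the number
$\gamma_j(q)=g(\chi_q^j,1)/|q|$ has modulus $1$.

\subsection{Two identities for Gauss sums}

\begin{lemma}[The M\"obius function from Gauss sums]\label{lem:mobius}
There is a function $\xi$ on the primary elements, of modulus $1$ and
periodic modulo $M$, such that $\xi(nf^6)=\xi(n)$ and
\[
\xi(q)\chi_q(-M)\gamma_1(q)\gamma_2(q)=\mu(q)\alpha(q)
\qquad(q\text{ squarefree}).
\]
\end{lemma}

\begin{proof}
At a prime $p$ we have the formula $\gamma_2^3=-\alpha(p)$ for the cubic
Gauss sum and the Hasse--Davenport duplication formula
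$\gamma_1\gamma_4=\overline{\chi_p(4)}\gamma_2\gamma_3$ \cite{ir,bew}.
As $\gamma_4=\gamma_2^{-1}$, they give the case $q=p$ of
\[
\gamma_1(q)\gamma_2(q)/\gamma_3(q)=\mu(q)\alpha(q)\overline{\chi_q(4)}.
\]
The cross factors from \eqref{eq:crt} cancel on the left because $1+2=3$.
Both sides are therefore multiplicative, and the identity holds for all
squarefree $q$.
Hecke's reciprocity formula for quadratic Gauss sums
\cite[Chapter~VIII]{hecke} reads
\[
\gamma_3(q)=\frac1{|q|}\sum_{x\bmod q}e(x^2/q)=G(q),
\qquad\text{where}\quad G(n)=\frac12\sum_{y\bmod2}e(-ny^2/4).
\]
The function $G$ is periodic modulo $4$.
Substituting $y\mapsto fy$ shows that $G(nf^2)=G(n)$, so $|G(n)|=1$ for
every primary $n$.
Take $\xi(n)=\chi_n(4)\overline{\chi_n(-M)G(n)}$, which is periodic by (R2).
\end{proof}

For squarefree $q\mid n$, let $n_q$ be the largest primary divisor of $n$
composed of primes dividing $q$, and regard $\chi_{n_q}$ as a character
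modulo $q$.
Let $\mathcal D(n)$ be the set of squarefree $q\mid n$ for which $n/n_q$
is a sixth power.

\begin{lemma}[Additive expansion of the symbol]\label{lem:expand}
There are constants with $|C(n,q)|\le|q|^{-1}$ such that
\[
\chi_n(x)=\sum_{q\in\mathcal D(n)}C(n,q)\,g(\overline{\chi_{n_q}},x)
\qquad(x\in\OO).
\]
For squarefree $q$ and any $f$,
\[
C(qf^6,q)=\frac{\chi_q(-1)\gamma_1(q)}{|q|}
\prod_{p\mid f,\ p\nmid q}\Bigl(1-\frac1{Np}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $\psi$ be the component of $\chi_n$ at a prime $p\mid n$.
It is principal exactly when the exponent of $p$ in $n$ is divisible by $6$.
By \eqref{eq:local}, $\psi(x)$ equals $g(\bar\psi,x)/g(\bar\psi,1)$ if
$\psi$ is nonprincipal, and $(1-1/Np)-g(\bar\psi,x)/Np$ if it is principal.
Multiply over $p\mid n$, let $q$ be the product of the primes at which a
Gauss sum is selected, and apply \eqref{eq:crt}.
For the last formula use $1/g(\overline{\chi_q},1)=\chi_q(-1)\gamma_1(q)/|q|$.
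\end{proof}

\subsection{The smoothed sum}

Let $\eta$ be the trivial character or $\chi_{-4}$, and put
$\nu(n)=\eta(Nn)$.
Our smooth weight and its Mellin transform are
\begin{equation}\label{eq:W}
W(y)=\sqrt y\,K_{1/3}(\sqrt y),\qquad
\widehat W(s)=\int_0^\infty W(y)y^{s-1}\,\mathrm dy
=4^s\,\Gamma(s+\tfrac13)\Gamma(s+\tfrac23),
\end{equation}
where $K_{1/3}$ is the Bessel function and $\Re s>-1/3$.
For each $\sigma\ge0$ we have $0<W(y)\ll_\sigma y^{-\sigma}$ on $(0,\infty)$.
Put $t(n)=\gamma_2(c)|d|$ if $n=cd^3$ with $c,d$ primary and $c$
squarefree, and put $t(n)=0$ otherwise.
Here $c$ and $d$ need not be coprime.
For $X\ge1$, define
\[
T(r)=\sum_n\nu(n)\xi(n)\overline{\alpha(n)}\,t(n)\,\chi_n(r)\,W(Nn/X).
\]

Fix a nonzero $V\ge0$ in $C_c^\infty((0,1))$.
For $z\in\mathbb C$ and $v>0$, form the incomplete Eisenstein series
\begin{equation}\label{eq:E}
E(z,v)=\sum_{a\text{ primary}}\ \sum_{b\equiv1\ (M)}\chi_b(a)\,
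V\Bigl(\frac{|a+bz|^2}{v}+|b|^2v\Bigr)
=\sum_rB(r,v)\,e(rz/M).
\end{equation}
The double sum is locally finite and has period $M\OO$ in $z$, and the
second equality defines $B$.
We shall compute in two ways the sum
\[
I(X)=\sum_rB(r,X^{-1/2})\,T(r).
\]
It converges absolutely, since $T(r)$ is bounded in $r$ and $E$ is smooth.

\subsection{Mellin transform of the main term}

Define a multiplicative function $\beta$, supported on the elements
$n=qf^6$ with $q$ squarefree, and its smoothed sum by
\[
\beta(n)=\nu(n)\mu(q)\bar f^{\,6}\,\frac{\varphi(n)}{Nn},\qquad
S(X)=\sum_n\beta(n)\Bigl(\frac{Nn}X\Bigr)^{-1/3}W\Bigl(\frac{Nn}X\Bigr)
\quad(X>0).
\]
The series $D(s)=\sum_n\beta(n)(Nn)^{-s}$ converges absolutely for
$\Re s>1$.
Hence $S(X)\ll_\sigma X^\sigma$ for every $\sigma>1$, and
\begin{equation}\label{eq:mellin}
\int_0^\infty S(X)X^{-s}\,\frac{\mathrm dX}X=\widehat W(s-\tfrac13)D(s)
\qquad(\Re s>1).
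\end{equation}

\subsection{Two propositions}

\begin{proposition}[Upper bound]\label{prop:upper}
For $X\ge1$ we have $I(X)\ll X^{1+\eps}$.
\end{proposition}

\begin{proposition}[Main term]\label{prop:main}
There is a constant $\kappa>0$ such that, for $X\ge1$,
\[
I(X)=\kappa X^{1/12}S(X)+O(X^{1+\eps}).
\]
\end{proposition}

\subsection{Outline of the proof}

The function $E$ is bounded and varies on the scale $v$.
The weights $B(r,X^{-1/2})$ therefore have bounded $\ell^2$-norm and are
concentrated on $Nr\ll X$.
In that range the theta reflection and the quadratic large sieve show that
$T(r)\ll X^{1/2+\eps}$ in mean square.
Cauchy's inequality then gives Proposition~\ref{prop:upper}.

For Proposition~\ref{prop:main} we sum over $r$ first.
If $n$ is squarefree, this amounts to summing $\overline{\chi_n}(h)$
against the values of $E$ above the fractions $Mh/n$, with a factor
$\gamma_1(n)/|n|$ in front.
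The transformation law of $E$ supplies $\chi_n(h)$, so only Ramanujan sums
remain.
These have size about $Nn$ at frequency zero, and about $1$ on average
elsewhere.
In the zero frequency, $\gamma_1(n)$ combines with $t(n)=\gamma_2(n)$ to
give $\mu(n)$.

The two propositions yield $S(X)\ll X^{11/12+\eps}$, and the theorem
follows from \eqref{eq:mellin}.

\section{Proof of the upper bound}

\subsection{The cubic theta function and the quadratic large sieve}
\label{sec:inputs}

For $m\ne0$ put $\delta(m)=\max\{|d|:d\in\OO,\ d^3\mid m\}$.
The group $SL_2(\mathbb C)$ acts in the usual way on the points
$P=(z,v)$ of $\mathbb C\times(0,\infty)$.
Our $\theta$ is the complex conjugate of the function in
\cite{patterson}.
The properties below come from Sections~2, 7, and~8 of that paper and are
collected in \cite[Section~5 and Appendix~A]{dr}.
The bound in (b) is read off from the explicit formulas for the
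coefficients given there.

\begin{theorem}[Kubota, Patterson]\label{thm:theta}
There is a smooth function $\theta(z,v)$ with the following properties.
\begin{itemize}
\item[(a)] It is invariant under $SL_2(\mathbb Z)$.
If $A=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\OO)$
is congruent to the identity modulo $3$, then
$\theta(AP)=\overline{(c/a)_3}\,\theta(P)$.
\item[(b)] For each $A\in SL_2(\OO)$,
\[
\theta(A(z,v))=\tau_A(0)v^{2/3}+\sum_{m\ne0}\tau_A(m)\,
vK_{1/3}\Bigl(\frac{4\pi|m|v}9\Bigr)e\Bigl(\frac{mz}{3\lambda}\Bigr),
\qquad\tau_A(m)\ll\delta(m).
\]
\item[(c)] The coefficients $\tau(m)$ for the identity matrix vanish
unless $\lambda\mid m$.
For primary $n$,
$\tau(\lambda n)=3^{5/2}\,\overline{\chi_n(\lambda)}^{\,2}\,t(n)$.
\end{itemize}
\end{theorem}

Conjugating $A$ by
$\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$
shows that the multiplier in (a) also equals $\overline{(b/d)_3}$.

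The second input extends Heath-Brown's inequality \cite{hb}.
It is \cite[Theorem~1.1]{gl} for the quadratic Hecke family
$(k)\mapsto(n/k)_2$, whose classes are the residues of $n$ modulo $4$.
A star restricts a sum to squarefree primary elements.

\begin{theorem}[Goldmakher, Louvel]\label{thm:sieve}
For $K,L\ge1$ and complex numbers $z_n$,
\[
\sideset{}{^*}\sum_{Nk\le K}\Bigl|\sideset{}{^*}\sum_{Nn\le L}
z_n\chi_k(n)^3\Bigr|^2
\ll(K+L)^{1+\eps}\sideset{}{^*}\sum_{Nn\le L}|z_n|^2 .
\]
\end{theorem}

Let $\mathcal F$ be the set of nonzero $w\in\OO$ in which no primary prime
has exponent exactly $1$.
Every nonzero element of $\OO$ is uniquely $kw$, with $w\in\mathcal F$ and
$k$ squarefree, primary, and prime to $w$.
Moreover,
\begin{equation}\label{eq:full}
\sum_{w\in\mathcal F}\delta(w)|w|^{-1-\eps}<\infty,
\end{equation}
because the Euler factors at $2$ and $\lambda$ converge, and the factor at
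$p$ is
$1+\sum_{j\ge2}|p|^{\lfloor j/3\rfloor-j-j\eps}=1+O((Np)^{-1-\eps})$.

\begin{lemma}[Large sieve with theta coefficients]\label{lem:sieve}
Let $K\ge1$ and $L>0$.
If $z_m\ll\delta(m)$ and $L_k\asymp L$, then
\[
\sideset{}{^*}\sum_{Nk\sim K}
\Bigl|\sum_{m\ne0}z_m\chi_k(m)^3W(Nm/L_k)\Bigr|^2\ll(K+L)^{1+\eps}L.
\]
\end{lemma}

\begin{proof}
Consider a dyadic block $Nm\sim Y$, at first without the weight $W$.
Write $m=nw$ as above, so that $\delta(m)=\delta(w)$, and apply
Theorem~\ref{thm:sieve} for each $w$.
By the triangle inequality and \eqref{eq:full}, the $\ell^2$-norm of the
block over $k$ is
\[
\ll(K+Y)^{1/2+\eps}\,Y^{1/2}\sum_{w\in\mathcal F,\ Nw<2Y}\frac{\delta(w)}{|w|}
\ll(K+Y)^{1/2+2\eps}\,Y^{1/2}.
\]
This bound is unchanged if $z_m$ is multiplied by $(Nm/Y)^{-s}$ with
$\Re s\ge0$.
We restore the weight by Mellin inversion on $\Re s=0$ or $\Re s=2$,
which multiplies the bound by $O(\min(1,(L/Y)^2))$.
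Now sum over dyadic $Y\ge1$.
\end{proof}

\subsection{Cubic reflection}

\begin{lemma}[Reflection inequality]\label{lem:reflection}
Fix a function $\rho$ on the primary elements, periodic modulo $M$, and
fix a residue class modulo $M^2$.
There are finitely many sequences $z_j(m)\ll\delta(m)$ and constants
$C_j>0$ such that, for every squarefree primary $q$ in that class, every
character $\psi$ modulo $q$, and every $X>0$,
\[
\Bigl|\sum_n\rho(n)\overline{\alpha(n)}\,t(n)\,g(\bar\psi,n)
W\Bigl(\frac{Nn}X\Bigr)\Bigr|
\le\frac X{Nq}\sum_j\Bigl|\sum_{m\ne0}z_j(m)\,g(\psi\chi_q^2,m)
W\Bigl(\frac{C_jX\,Nm}{(Nq)^2}\Bigr)\Bigr|.
\]
\end{lemma}

\begin{proof}
The sum on the left is $\sum_{h\bmod q}\bar\psi(h)\Theta(h/q)$, where
\[
\Theta(z)=\sum_n\rho(n)\overline{\alpha(n)}\,t(n)W(Nn/X)e(nz).
\]
We take the representatives $h$ prime to $q$ and divisible by $M$.
Define $v$ by $4\pi\sqrt3\,v/9=X^{-1/2}$.
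Extend $\rho(n)\chi_n(\lambda)^2$ by zero to $\OO$ and expand it in
additive characters modulo $M$.
By Theorem~\ref{thm:theta}(b),(c), this writes $\Theta(z)$ as a fixed
finite linear combination of functions $(\partial_{\bar z}\theta)(z_0+3z,v)$
with $z_0\in3M^{-1}\OO$.
It is enough to treat one of them.
Write $z_0=a_0/c_0$ in lowest terms, so that $c_0\mid24$.
Adding a rational integer to $z_0$ does not change $\theta$, so we may
assume that neither $2$ nor $\lambda$ divides $a_0$.
After multiplying $a_0$ and $c_0$ by a unit, $a_0$ is primary.

We have $z_0+3h/q=a/c$ with $a=a_0q+3c_0h$ and $c=c_0q$.
Here $a$ is primary and prime to $c$.
Choose $d$ with $ad\equiv1\pmod{Mc}$, and put
\[
b=\frac{ad-1}c,\qquad
A=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad
A_0=\begin{pmatrix}1&0\\c_0&1\end{pmatrix}.
\]
Then $AA_0^{-1}$ is congruent to the identity modulo $3$, and its second
column is $(b,d)$.
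Since $M\mid b$ and $ad\equiv1\pmod b$, (R2) gives
$\chi_d(b)=\overline{\chi_a(b)}=\chi_a(-c)$.
By (R1) and (R2),
\[
(b/d)_3=\chi_a(c_0)^2\chi_a(q)^2=\chi_{a_0q}(c_0)^2\chi_q(3c_0h)^2 .
\]
With $\theta_0(P)=\theta(A_0P)$, it follows that
$\theta(P)=\Omega\,\overline{\chi_q(h)}^{\,2}\theta_0(A^{-1}P)$,
where $|\Omega|=1$ and $\Omega$ is independent of $h$.
Now
\[
A^{-1}\Bigl(\frac ac+z,v\Bigr)
=\Bigl(-\frac dc-\frac{\bar z}{c^2(|z|^2+v^2)},\
\frac v{|c|^2(|z|^2+v^2)}\Bigr).
\]
Differentiation at $z=0$ gives
\[
(\partial_{\bar z}\theta)\Bigl(\frac ac,v\Bigr)
=-\frac{\Omega\,\overline{\chi_q(h)}^{\,2}}{c^2v^2}\,
(\partial_z\theta_0)\Bigl(-\frac dc,\frac1{|c|^2v}\Bigr).
\]
The modulus of $(cv)^{-2}$ is a constant times $X/Nq$.
The derivative removes the constant term of $\theta_0$, so the last factor
is a constant times
\[
\sum_{m\ne0}\tau_{A_0}(m)\alpha(m)\,
W\Bigl(\frac{CX\,Nm}{(Nq)^2}\Bigr)\,e\Bigl(\frac{-md}{3\lambda c_0q}\Bigr),
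\]
where $C>0$ depends only on $c_0$.

We know that $d\equiv(a_0q)^{-1}\pmod{3\lambda c_0}$ and
$d\equiv(3c_0h)^{-1}\pmod q$.
By the Chinese remainder theorem, the additive character is a product of
two factors.
The first depends only on $m$ and on $q\bmod M^2$, and we absorb it into
$z_j(m)$.
The second is $e(m\ell h^{-1}/q)$, with
$\ell\equiv-(9\lambda c_0^2)^{-1}\pmod q$.
Summing it against $\bar\psi(h)\overline{\chi_q(h)}^{\,2}$ gives
$g(\psi\chi_q^2,m)$ times a number of modulus $1$ that is independent of $m$.
\end{proof}

\subsection{The mean square and the upper bound}

\begin{lemma}[Mean square of the twists]\label{lem:mean-square}
For $R\ge X\ge1$,
\begin{equation}\label{eq:mean-square}
\sum_{Nr\le R}|T(r)|^2\ll R^{2+\eps}.
\end{equation}
\end{lemma}

\begin{proof}
Only $n=1$ contributes to $T(0)$, so $T(0)\ll1$.
For $r\ne0$ write $r=kw$ with $w\in\mathcal F$, as above.
Fix $w$, the class of $k$ modulo $M^2$, and a dyadic range $Nk\sim K$ with
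$1\le K\le R/|w|^2$.
Let $w=w_0w_1$, where $w_1$ is primary and $w_0$ is a unit times powers of
$2$ and $\lambda$.
By (R1), and by (R2) applied to the units, $2$, and $\lambda$,
\[
\nu(n)\xi(n)\chi_n(r)=\rho(n)\chi_{kw_1}(n).
\]
Here $\rho$ is periodic modulo $M$, is the same for all $k$ in the class,
and belongs to a fixed finite set of functions.

Expand $\chi_{kw_1}(n)$ by Lemma~\ref{lem:expand}.
The moduli are $q=kq_0$ with $q_0\in\mathcal D(w_1)$.
The Gauss sums are $g(\bar\psi,n)$ with $\psi=\chi_k\psi_0$, where
$\psi_0$ is a character modulo $q_0$ independent of $k$.
Apply Lemma~\ref{lem:reflection}.
Up to a factor of modulus $1$ independent of $m$, \eqref{eq:crt} and
\eqref{eq:local} show that $g(\psi\chi_q^2,m)$ equals
\[
|k|\,\chi_k(m)^3\,g(\psi_0\chi_{q_0}^2,m).
\]
The last factor is independent of $k$ and has modulus at most $|q_0|^2$.
Thus $|T(kw)|$ is at most a sum of $O(R^\eps)$ terms
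\[
\frac X{K|q_0|}\Bigl|\sum_{m\ne0}z_m\chi_k(m)^3W(Nm/L_k)\Bigr|,
\qquad L_k\asymp L=\frac{K^2|q_0|^4}X,
\]
with $z_m\ll\delta(m)$ independent of $k$.
Since $q_0^2\mid w$, we have $|q_0|^2\le|w|$, and so $L\le R^2$.
By Lemma~\ref{lem:sieve}, the sum over $k$ of the square of each term is
\[
\ll R^\eps\frac{X^2(K+L)L}{K^2|q_0|^2}
=R^\eps\bigl(XK|q_0|^2+K^2|q_0|^6\bigr)\ll\frac{R^{2+\eps}}{|w|}.
\]
Sum over $K$, over the classes, and, using \eqref{eq:full}, over $w$ with
$Nw\le R$.
\end{proof}

\begin{lemma}[Size of the weights]\label{lem:weights}
Uniformly for $v>0$,
\begin{equation}\label{eq:parseval}
\sum_r\bigl(|B(r,v)|^2+|v\partial_vB(r,v)|^2\bigr)(1+v^2Nr)^3\ll1.
\end{equation}
\end{lemma}

\begin{proof}
Only coprime pairs $(a,b)$ contribute to \eqref{eq:E}.
To such a pair attach the vector $y=((a+bz)/\sqrt v,\ b\sqrt v)\in\mathbb C^2$,
so that its term is $\chi_b(a)V(\|y\|^2)$.
Distinct coprime pairs of primary elements are not proportional.
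Their vectors therefore satisfy
$\|y\|\,\|y'\|\ge|\det(y,y')|=|ab'-a'b|\ge1$, and the terms have disjoint
supports.
The operators $v\partial_z$, $v\partial_{\bar z}$, and $v\partial_v$ act
on functions of $y$ as fixed linear vector fields.
Hence any fixed product of them takes $E$ to a bounded function.
Parseval's identity now gives \eqref{eq:parseval}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
By Cauchy's inequality, \eqref{eq:parseval}, and \eqref{eq:mean-square},
\[
|I(X)|^2\ll\sum_r|T(r)|^2(1+Nr/X)^{-3}
\ll\sum_{j\ge0}2^{-3j}(2^jX)^{2+\eps}\ll X^{2+\eps}.\qedhere
\]
\end{proof}

\section{Derivation of the main term}\label{sec:main-term}

\subsection{The sextic transformation}

For primary $q$, define the companion of \eqref{eq:E} by
\[
E_q(z,v)=\sum_{u\text{ primary}}\ \sum_{x:\ qx\equiv1\ (M)}\chi_x(u)\,
V\Bigl(\frac{|x+uz|^2}{v}+|u|^2v\Bigr)=\sum_mB_q(m,v)\,e(mz/M).
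\]
It has period $M\OO$ in $z$ by (R2), and it depends only on $q\bmod M$.
The proof of Lemma~\ref{lem:weights} applies with $(x,u)$ in place of
$(a,b)$, so $B_q$ also satisfies \eqref{eq:parseval}.

\begin{lemma}[Transformation of the weights]\label{lem:sextic}
If $q$ is primary and $(h,q)=1$, then
\[
\sum_rB(r,v)\,e\Bigl(\frac{rh}q\Bigr)
=\chi_q(Mh)\sum_mB_q\Bigl(m,\frac1{vNq}\Bigr)
e\Bigl(\frac{m(M^2h)^{-1}}q\Bigr).
\]
\end{lemma}

\begin{proof}
Put $H=Mh$ and $v'=1/(vNq)$, and choose $k,d$ with $kq-dH=1$ and $M\mid d$.
Since $-d/M\equiv(M^2h)^{-1}\pmod q$, the claim is that
\[
E(H/q,v)=\chi_q(H)\,E_q(-d/q,v').
\]
We compare the two sides term by term through the substitution
\[
(u,x)=(qa+Hb,\ da+kb),\qquad(a,b)=(ku-Hx,\ qx-du).
\]
Modulo $M$ we have $u\equiv qa$ and $b\equiv qx$, so the ranges of
summation correspond.
The arguments of $V$ agree, because $|a+bH/q|^2/v=|u|^2v'$ and
$|b|^2v=|x-ud/q|^2/v'$.
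It remains to prove
\begin{equation}\label{eq:kubota}
\chi_b(a)=\chi_q(H)\chi_x(u).
\end{equation}
For $y\in M\OO$, replacing $(d,k)$ by $(d+yq,k+yH)$ replaces $x$ by $x+yu$
and, by (R2), preserves $\chi_x(u)$.
As $(d,q)=(b,M)=1$, the Chinese remainder theorem lets us arrange in this
way that $(d,b)=1$.
Using $b\equiv1\pmod M$ and (R1), we find
\[
\chi_b(-d)\chi_b(a)=\chi_b(-x)=\chi_b(x)=\chi_x(b)=\chi_x(-d)\chi_x(u).
\]
Also $b\equiv qx\pmod d$, so (R2) gives
$\chi_q(-d)\chi_x(-d)=\chi_b(-d)\ne0$.
Cancel $\chi_x(-d)$ and use $-dH\equiv1\pmod q$ to obtain \eqref{eq:kubota}.
\end{proof}

\begin{lemma}[Zero and nonzero frequencies]\label{lem:frequencies}
There is a constant $\kappa>0$ such that, for all primary $q$ and all
$v,U>0$,
\begin{gather}
B_q(0,v)=\kappa v^{5/6}+O(v^{1-\eps}),\label{eq:zero}\\
\sum_{m\ne0}(Nm)^\eps\sup_{U\le v\le2U}|B_q(m,v)|\ll U^{-1-2\eps}.
\label{eq:nonzero}
\end{gather}
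\end{lemma}

\begin{proof}
Integrate $E_q$ over $\mathbb C/M\OO$, and for each $u$ group the $x$ into
classes modulo $Mu$.
Each class unfolds to $\chi_x(u)$ times
\[
\int_{\mathbb C}V\Bigl(\frac{|uz|^2}v+|u|^2v\Bigr)\,\mathrm d^2z
=\frac{\pi v}{Nu}\int_{vNu}^\infty V(y)\,\mathrm dy.
\]
The classes run through all residues modulo $u$, and the sign in (R1) is
the same for all of them.
Hence the sum of $\chi_x(u)$ over the classes is $\varphi(u)$ if $u=f^6$,
and zero otherwise.
With $F(y)=\int_{y^6}^\infty V$ and a constant $c_1>0$, we get
\[
B_q(0,v)=c_1v\sum_f\frac{\varphi(f)}{Nf}F(v^{1/6}Nf)
=c_1v\sum_l\frac{\mu(l)}{Nl}\sum_fF(v^{1/6}Nl\,Nf).
\]
The function $z\mapsto F(|z|^2)$ is smooth and supported in the open unit
disk, and the primary elements form a union of cosets of $6\OO$.
Therefore $\sum_fF(Nf/Y)=c_2Y+O(\min(1,Y))$ with $c_2>0$.
This follows from Poisson summation if $Y\ge1$, and the sum is empty if
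$Y<1$.
Take $Y=v^{-1/6}/Nl$ and use $\min(1,Y)\le Y^{6\eps}$.
This proves \eqref{eq:zero} with $\kappa=c_1c_2\prod_p(1-(Np)^{-2})$.

For all $v>0$ we have
$\sum_{m\ne0}(Nm)^{2\eps}(1+v^2Nm)^{-3}\ll v^{-2-4\eps}$.
So Cauchy's inequality and \eqref{eq:parseval} give
\[
\sum_{m\ne0}(Nm)^\eps\bigl(|B_q(m,v)|+|v\partial_vB_q(m,v)|\bigr)
\ll v^{-1-2\eps}.
\]
The supremum in \eqref{eq:nonzero} is at most
$|B_q(m,U)|+\int_U^{2U}|\partial_vB_q(m,v)|\,\mathrm dv$, and
\eqref{eq:nonzero} follows.
\end{proof}

\subsection{Ramanujan sums and the main term}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Put $v_q=\sqrt X/Nq$.
For $q\in\mathcal D(n)$ let $\psi=\chi_{n_q}\overline{\chi_q}$, a
character modulo $q$.
Expand $\chi_n(r)$ by Lemma~\ref{lem:expand}, apply
Lemma~\ref{lem:sextic}, and take $(M^2h)^{-1}$ as the new variable modulo
$q$.
This gives
\begin{equation}\label{eq:key}
\sum_rB(r,X^{-1/2})\chi_n(r)
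=\sum_{q\in\mathcal D(n)}C(n,q)\chi_q(M)\psi(M^2)
\sum_mB_q(m,v_q)\,g(\psi,m).
\end{equation}
To recover $I(X)$, multiply by
$\nu(n)\xi(n)\overline{\alpha(n)}t(n)W(Nn/X)$ and sum over $n$.
Write $I(X)=I_0+I_1$, where $I_0$ comes from $m=0$ and $I_1$ from $m\ne0$.

The sum $g(\psi,0)$ vanishes unless $\psi$ is principal, which means that
$n=qf^6$.
In that case $g(\psi,0)=\varphi(q)$ and $t(n)=\gamma_2(q)Nf$.
Lemmas~\ref{lem:mobius} and~\ref{lem:expand} then give
\[
\nu(n)\xi(n)\overline{\alpha(n)}\,t(n)\,C(n,q)\chi_q(M)\varphi(q)
=\frac{\beta(n)|q|}{(Nf)^2}.
\]
Hence
\[
I_0=\sum_{n=qf^6}\frac{\beta(n)|q|}{(Nf)^2}\,B_q(0,v_q)\,W(Nn/X),
\]
with $q$ squarefree.
Since $|q|(Nf)^{-2}v_q^{5/6}=X^{1/12}(Nn/X)^{-1/3}$, the leading term of
\eqref{eq:zero} contributes exactly $\kappa X^{1/12}S(X)$.
By $|\beta(n)|\le(Nf)^3$ and $W(y)\ll y^{-1/2-2\eps}$, the error term
contributes
\[
\ll\sum_{q,f}|q|\,Nf\,\Bigl(\frac{\sqrt X}{Nq}\Bigr)^{1-\eps}
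\Bigl(\frac X{Nq\,(Nf)^6}\Bigr)^{1/2+2\eps}
\ll X^{1+2\eps}\sum_{q,f}(Nq)^{-1-\eps}(Nf)^{-2}\ll X^{1+2\eps}.
\]

We estimate $I_1$ in absolute value.
Let $n=cd^3$ with $c$ squarefree, and let $q\in\mathcal D(n)$.
A prime of $n$ that does not divide $d$ has exponent $1$ in $n$.
It therefore divides both $c$ and $q$, and $\psi$ is principal at that
prime.
By \eqref{eq:crt} and \eqref{eq:local},
\[
|g(\psi,m)|\le|d|\,N(m,q).
\]
Moreover, $c$ and $q$ differ only in primes dividing $d$.
Thus $Nn\ge Nq\,(Nd)^2$, and each pair $(q,d)$ arises from $O((Nd)^\eps)$
values of $c$.
Use $|t(n)|=|d|$, $|C(n,q)|\le|q|^{-1}$, and $W(y)\ll y^{-\sigma}$ with
$\sigma=3/2+3\eps$.
We obtain
\[
I_1\ll X^\sigma\sum_d(Nd)^{1+\eps-2\sigma}
\sum_q(Nq)^{-1/2-\sigma}\sum_{m\ne0}|B_q(m,v_q)|\,N(m,q).
\]
The sum over $d$ converges.
Split $q$ into classes modulo $M$ and dyadic ranges $Nq\sim Q$.
For $m\ne0$,
\[
\sum_{Nq\sim Q}N(m,q)\ll\sum_{l\mid m}Nl\cdot\frac Q{Nl}\ll Q\,(Nm)^\eps.
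\]
Applying \eqref{eq:nonzero} with $U=\sqrt X/(2Q)$, we conclude that
\[
I_1\ll X^\sigma\sum_{Q=1,2,4,\ldots}Q^{1/2-\sigma}
\Bigl(\frac Q{\sqrt X}\Bigr)^{1+2\eps}
=X^{1+2\eps}\sum_{Q=1,2,4,\ldots}Q^{-\eps}\ll X^{1+2\eps}.\qedhere
\]
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions~\ref{prop:upper} and~\ref{prop:main} give
$S(X)\ll X^{11/12+\eps}$ for $X\ge1$.
As $X\to0$, the function $S(X)$ decays faster than any power.
The integral in \eqref{eq:mellin} is thus holomorphic for $\Re s>11/12$.
By \eqref{eq:W}, $\widehat W(s-1/3)$ is holomorphic and never zero there,
so $D(s)$ continues holomorphically to this half-plane.

Put $x_p=\nu(p)(Np)^{-s}$ and $y_p=\bar p^{\,6}(Np)^{-6s}$.
The Euler factor of $D$ at $p$ is
\[
1+\Bigl(1-\frac1{Np}\Bigr)\frac{y_p-x_p}{1-y_p}
=\frac{1-x_p}{1-y_p}\Bigl(1+\frac{x_p-y_p}{(1-x_p)Np}\Bigr).
\]
With $L(s)=\prod_p(1-x_p)^{-1}$, we therefore have, for $\Re s>1$,
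\begin{equation}\label{eq:euler}
D(s)L(s)=\prod_p\frac1{1-y_p}\Bigl(1+\frac{x_p-y_p}{(1-x_p)Np}\Bigr).
\end{equation}
For $\Re s>11/12$ we have $|x_p|\le(Np)^{-11/12}<1/2$ and
$|y_p|\le(Np)^{-5/2}<1/2$.
Since $Np\ge7$, every factor on the right is nonzero there, and the
product converges absolutely and uniformly.
It defines a holomorphic function without zeros.

The function $L(s)$ is $L(s,\eta)L(s,\eta\chi_{-3})$ with the Euler
factors at $2$ and $3$ removed.
Both Dirichlet $L$-functions are holomorphic away from $s=1$.
So \eqref{eq:euler} persists for $\Re s>11/12$, $s\ne1$, and it shows that
$L(s,\eta)\ne0$ at these points.
Our two choices of $\eta$ give $\zeta(s)L(s,\chi_{-4})\ne0$.
At the remaining point $s=1$, the function $\zeta_{\mathbb Q(i)}$ has a pole.
\end{proof}

\section{AI statement}

This paper was worked out and written by Claude, an AI model made by
Anthropic.
It has not been refereed or formally verified.

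\end{document}
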